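\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\C{\mathbb C}\def\D{\mathbb D}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\E{\mathbb E}
\def\Hc{\mathcal H}\def\Dc{\mathcal D}\def\Pc{\mathcal P}\def\Ac{\mathcal A}\def\Ic{\mathcal I}\def\Sc{\mathcal S}\def\Kc{\mathcal K}\def\Vc{\mathcal V}\def\Fs{\mathscr F}\def\Rs{\mathscr R}
\def\bA{\mathbf A}\def\bE{\mathbf E}\def\bH{\mathbf H}\def\bK{\mathbf K}\def\bL{\mathbf L}\def\bN{\mathbf N}\def\bP{\mathbf P}\def\bS{\mathbf S}\def\bT{\mathbf T}\def\bU{\mathbf U}\def\bV{\mathbf V}\def\bW{\mathbf W}\def\bX{\mathbf X}
\def\bd{\mathbf d}\def\bm{\mathbf m}\def\bq{\mathbf q}\def\ba{\boldsymbol\alpha}\def\bxi{\boldsymbol\xi}\def\bl{\boldsymbol\lambda}
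\def\ii{\mathrm i}\def\dd{\mathrm d}\def\eps{\varepsilon}\def\wt{\widetilde}\def\la{\langle}\def\ra{\rangle}\def\cL{c_{\mathrm L}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Sp{\mathrm{Sp}}

\title{Jordan blocks and the conformal bootstrap in\\ Compactified Imaginary Liouville Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Compactified Imaginary Liouville Theory (CILT) is a path integral with rational central charge $c<1$. It satisfies Segal's axioms and was conjectured to be a logarithmic Conformal Field Theory. We prove this conjecture and establish the conformal bootstrap of the theory in every genus, for all rational $\beta^2<2$ and all admissible radii. The Virasoro representation of CILT is conjugate to an explicit first-order deformation of the free field by Felder's differential. Consequently the Jordan blocks of the Hamiltonian have size at most two, and we count them by a character formula. Every correlation function on a closed surface is the limit of an absolutely convergent sum of explicit structure constants times Virasoro conformal blocks, as a twist of the charges tends to zero. The poles of the individual terms cancel, leaving at most one logarithm for each cutting curve.
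\end{abstract}

\tableofcontents

\section{Introduction}

On a closed Riemannian surface $(\Sigma,g)$, Compactified Imaginary Liouville Theory (CILT) is the Conformal Field Theory (CFT) given by the formal integral
\[
\la F\ra_{\Sigma,g}=\int F(\phi)\exp\Big(-\frac1{4\pi}\int_\Sigma\big(|d\phi|_g^2+\ii QK_g\phi\big)\,\dd v_g-\mu\int_\Sigma e^{\ii\beta\phi}\,\dd v_g\Big)\,\mathrm D\phi
\]
over maps $\phi:\Sigma\to\mathbb R/2\pi R\Z$. Guillarmou, Kupiainen and Rhodes \cite{GKR} constructed it and proved Segal's axioms when
\begin{equation}\label{standing}
0<\beta<\sqrt2,\qquad Q=\frac\beta2-\frac2\beta,\qquad \beta R,\ QR\in\Z,\qquad\mu\in\C .
\end{equation}
These are our standing assumptions. They imply that $\tau:=\beta^2/4=p/p'$ with coprime positive integers $p,p'$. The central charge is $\cL=1-6Q^2=1-6(p-p')^2/pp'$. The primary fields $V_{(\alpha,m)}$ are labelled by the charges $(\alpha,m)\in\Lambda:=R^{-1}\Z\times\Z$ with $\alpha>Q$. To any $(\alpha,m)\in\C\times\Z$ we attach conformal weights $h(u),h(\wt u)$, where
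\begin{equation}\label{udef}
u=\tfrac\beta2(\alpha-Q+mR),\qquad\wt u=\tfrac\beta2(\alpha-Q-mR),\qquad h(u)=\frac{u^2-(1-\tau)^2}{4\tau}.
\end{equation}
Note that $u-\wt u\in\Z$.

In \cite{GKR}, CILT is conjectured to be \emph{logarithmic}, meaning that its Hamiltonian decomposes into Jordan blocks, some of them nontrivial. Two questions are raised there: which indecomposable Virasoro representations occur, and what form the conformal bootstrap takes. For the real Liouville theory, the bootstrap was proved in \cite{GKRV24,GKRV21} using the spectral theorem, which is not available here. Xiao and Xie \cite{XX} constructed the Hamiltonian $\bH$ and the generators $\bL_k,\wt\bL_k$ of CILT, and proved a Feynman--Kac formula and Ward identities; see also \cite{CU} for Ward identities and BPZ equations. They wrote down the expected bootstrap formula for four points on the sphere \cite[(1.1)]{XX}. It remained formal, because its structure constants and conformal blocks have poles. They also announce a work of Guillarmou, Rhodes and Xiao on the four-point function when $\beta^2$ or $(\alpha_1+\alpha_2-Q)\beta$ is irrational. That hypothesis avoids the poles, but it never holds for charges in $\Lambda$ under \eqref{standing}.

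We address both questions for all parameters \eqref{standing}. The state space is a sum $\Hc=\bigoplus_\Lambda\Hc_{\alpha,m}$ of \emph{sectors}, each the completion of a product $\Fs_u\otimes\Fs_{\wt u}$ of Fock modules. These carry Heisenberg operators $\bA_k,\wt\bA_k$ and free Virasoro operators $\bL^0_k,\wt\bL^0_k$, and $\bH^0=\bL_0^0+\wt\bL_0^0$ (see Section \ref{sec:back}). We call a sector \emph{resonant} if
\[
s:=u+r\tau\in\Z\qquad\text{for some }r\in\{1,\dots,p'-1\}.
\]
Such an $r$ is unique, and $\wt s:=\wt u+r\tau$ is also an integer. Felder's differential $\bd:\Fs_u\to\Fs_{u+2r\tau}$ is then defined; we normalize it in \eqref{ddef}. With $\gamma(x)=\Gamma(x)/\Gamma(1-x)$, set
\begin{equation}\label{Sdef}
\bS:=b_r\,\bd\otimes\bd\quad\text{on resonant sectors},\qquad
b_r:=-\frac2\beta\Big(\frac{\pi\mu}{\gamma(\tau)}\Big)^r\frac{\gamma(r\tau)}{\big((r-1)!\,\tau^{r-1}\big)^2},
\end{equation}
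and $\bS:=0$ on the other sectors. Let $\Vc^0$ be the algebraic sum of the spaces $\Fs_u\otimes\Fs_{\wt u}$ over $\Lambda$, and let $\Vc$ be the span of the generalized eigenvectors of $\bH$.

\begin{thm}[\textbf{Logarithmic structure}]\label{thmA}\mbox{}
\begin{enumerate}[label=\emph{(\arabic*)}]
\item The operator $\bH$ has compact resolvent. It has the same eigenvalues and algebraic multiplicities as $\bH^0$, and $\Vc$ is dense in $\Hc$.
\item The operators $\bL_k,\wt\bL_k$ preserve $\Vc$ and form two commuting Virasoro representations of central charge $\cL$. There is a linear bijection $\bU:\Vc^0\to\Vc$ such that, for all $k\in\Z$,
\[
\bU^{-1}\bL_k\bU=\bL_k^0+[\bA_k,\bS],\qquad\bU^{-1}\wt\bL_k\bU=\wt\bL_k^0+[\wt\bA_k,\bS].
\]
\item Every Jordan block of $\bH$ has size one or two. Let $\mu\neq0$, and let $J(h,\wt h)$ be the number of blocks of size two on which $(\bL_0,\wt\bL_0)$ has generalized eigenvalues $(h,\wt h)$. Then
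\[
\sum_{h,\wt h}J(h,\wt h)\,x^h\wt x^{\wt h}=\sum_{(\alpha,m)\in\Lambda\text{ resonant}}\chi_{r,s}(x)\,\chi_{r,\wt s}(\wt x),\qquad
\chi_{r,s}(x):=\sum_{j\geq0}\frac{x^{h(|s|+r\tau+2jp)}-x^{h(|s|-r\tau+2(j+1)p)}}{\prod_{n\geq1}(1-x^n)}.
\]
\end{enumerate}
\end{thm}

The sector $(0,0)$ is resonant, with $r=s=\wt s=1$. So there are infinitely many nontrivial Jordan blocks whenever $\mu\neq0$. The bound two is not a consequence of the value of the central charge: for $p\geq2$, the triplet algebra of central charge $\cL$ has modules with blocks of size three \cite{Nak}.

We turn to the bootstrap. A pants decomposition presents a closed surface with marked points as a union of \emph{building blocks} $\Pc$. Each is a sphere with three ends, and each end is a hole or a puncture (a marked point). The holes are joined in pairs by annuli $\{|q_e|\leq|z|\leq1\}$ with $0<|q_e|<1$, one for each cutting curve $e$. We fix the blocks and write $(\Sigma_\bq,g_\bq)$ for the resulting surface.

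Three charges $(\ba,\bm)$ are \emph{neutral} if $\sum m_j=0$ and $n:=(2Q-\sum\alpha_j)/\beta$ is a nonnegative integer. Their structure constant is
\begin{equation}\label{Cdef}
C(\ba,\bm):=e^{\ii\pi R(n\beta m_2+\sum_{j<j'}\alpha_jm_{j'})}\Big(\frac{-\pi\mu}{\gamma(\tau)}\Big)^n\ \prod_{l=1}^n\Bigg(\gamma(l\tau)\prod_{j=1}^3\frac{\Gamma(u_j+l\tau)}{\Gamma(1-\wt u_j-l\tau)}\Bigg).
\end{equation}
A \emph{labelling} assigns a charge in $\Lambda$ to each end, subject to three rules: the punctures carry the charges of the given fields, the two holes of a cut carry charges of the form $(\alpha,m)$ and $(2Q-\alpha,-m)$, and every block is neutral. A \emph{twist} $\bxi$ assigns a real number to each end, so that the two holes of a cut carry opposite nonzero numbers and the three numbers of each block sum to zero. The Virasoro conformal blocks $\mathcal F,\wt{\mathcal F}$ are recalled in \eqref{block}.

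\begin{thm}[\textbf{Conformal bootstrap}]\label{thmB}
Let the marked points carry charges $(\alpha_j,m_j)\in\Lambda$ with $\alpha_j>Q$, and write $\mathcal G(\bq)=\la\prod_jV_{(\alpha_j,m_j)}\ra_{\Sigma_\bq,g_\bq}$. The following hold whenever $0<|q_e|<1$ for all $e$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item There is an absolutely convergent expansion
\[
\mathcal G(\bq)=\sum_{\mathbf h,\wt{\mathbf h}}\ \sum_{I\subset\{\text{cuts}\}}a_{\mathbf h,\wt{\mathbf h},I}\ \prod_eq_e^{h_e-\cL/24}\,\bar q_e^{\,\wt h_e-\cL/24}\prod_{e\in I}\log|q_e|,
\]
where each $(h_e,\wt h_e)$ runs over the joint spectrum of $(\bL_0^0,\wt\bL_0^0)$.
\item Let $\bxi$ be a twist. There is $\eps_0>0$, independent of $\bq$, such that for $0<|\eps|\leq\eps_0$ the series
\begin{equation}\label{boot}
\mathcal Z(\eps):=\sum_{\text{labellings }(\ba,\bm)}\ \prod_\Pc\Big(\sigma_\Pc(\bm_\Pc)\,C(\ba_\Pc+\eps\bxi_\Pc,\bm_\Pc)\Big)\ \mathcal F_{\ba+\eps\bxi,\bm}(\bq)\,\wt{\mathcal F}_{\ba+\eps\bxi,\bm}(\bar\bq)
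\end{equation}
converges absolutely, jointly in the labellings and in the levels of the conformal blocks. Its sum is holomorphic in $\eps$, the singularity at $\eps=0$ is removable, and
\[
\mathcal G(\bq)=Z\,\lim_{\eps\to0}\mathcal Z(\eps).
\]
The constant $Z>0$ does not depend on $\bq$, $\mu$ or the charges. The phases $\sigma_\Pc(\bm)$ come from the curvature term of the free theory (Lemma \ref{lem:amp}) and do not depend on $\bq$, $\mu$ or the electric charges.
\end{enumerate}
\end{thm}

\begin{remark}
A twist exists as soon as no cut separates off a piece without marked points. Indeed, every cut then lies on a cycle of the dual graph or on a path between two punctures, and a generic combination of the corresponding flows is a twist. One can always reach this situation by placing the identity field $V_{(0,0)}$ in each annulus and cutting on both sides of it. So part (2) computes every correlation function on every closed surface.

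For four points on the sphere, the sum \eqref{boot} is finite. The theorem then says that the factorization \cite[(1.1)]{XX} holds once $(\alpha_1,\alpha_4)$ is replaced by $(\alpha_1+\eps,\alpha_4-\eps)$ and $\eps\to0$. We do not treat $\beta^2\geq2$ or the boundary theory of \cite{BCILT}.
\end{remark}

Our main tool is a wave operator which intertwines the free and the interacting Virasoro actions, and which is meromorphic in the charge. Its counterpart in the real theory appears in \cite{GKRV24,BGKRV}. There its poles are related to the higher equations of motion \cite{Zam,BW}, and the cutting scheme is that of \cite{GKRV21}. The difficulty in CILT is that the resonant sectors sit on the poles, and that at rational $\tau$ a single sector resonates with infinitely many others. We show that one factor $1+\bS/\eps$ accounts for the whole singularity. The proof combines a uniqueness statement for screening operators with the vanishing of \eqref{Cdef} for $n\geq p'$.

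Several ingredients are classical. Screening operators are due to \cite{DF,TK,Fel}, and their link with the Sutherland operator underlies \cite{MY}. Formula \eqref{Cdef} is the complex Selberg integral of \cite{DF,Ner}, already used for the three-point function in \cite{GKR}. Logarithmic modules were built algebraically from Fock modules and screening operators in \cite{FFHST,Cro}. In physics, logarithmic correlators and blocks are obtained by letting poles cancel in a limit \cite{SV,NR,RRJ}.

\subsection*{Organization of the paper}
Section \ref{sec:back} fixes notation and lists the results we import. Section \ref{sec:spec} treats the spectrum and the wave operator. Section \ref{sec:three} evaluates the amplitudes of building blocks. Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{sec:jordan} and \ref{sec:boot}. A Gaussian estimate is deferred to Appendix \ref{app}.

\section{Background and notations}\label{sec:back}

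We write $\N=\{0,1,\dots\}$, $\D$ for the closed unit disk, $\T=\partial\D$ and $\la z\ra=2+|z|$. Identities for $\bL_k$ have antiholomorphic versions, which we use without restating them.

\subsection{The free field}
A boundary field is $\wt\varphi(\theta)=c+kR\theta+\varphi(\theta)$, with $c\in\mathbb R/2\pi R\Z$, $k\in\Z$ and $\varphi=\sum_{n\neq0}\varphi_ne^{\ii n\theta}$ real. The $\varphi_n$, $n>0$, are independent centered complex Gaussians with $\E|\varphi_n|^2=1/(2n)$. We give $k$ the counting measure and $c$ the uniform probability measure, and $\Hc$ is the resulting $L^2$ space. The sector $\Hc_{\alpha,m}$ consists of the functions $e^{\ii(\alpha-Q)c}\mathbf 1_{k=m}F(\varphi)$, and $|\alpha,m\ra$ corresponds to $F=1$. For an arbitrary $\alpha\in\C$, we let $\Hc_{\alpha,m}$ be another copy of $L^2(\dd\varphi)$.

On $\Hc_{\alpha,m}$ we set $\bA_0=-\frac12(\alpha+mR)$, $\wt\bA_0=-\frac12(\alpha-mR)$ and, for $n\neq0$,
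\[
\bA_n=\tfrac\ii2(\partial_{\varphi_n}+2n\varphi_{-n}\mathbf 1_{n<0}),\qquad
\wt\bA_n=\tfrac\ii2(\partial_{\varphi_{-n}}+2n\varphi_n\mathbf 1_{n<0}).
\]
These are two commuting Heisenberg algebras, with $[\bA_n,\bA_{-n}]=n/2$. The free Virasoro operators are $\bL_k^0=(k+1)Q\bA_k+\sum_n:\!\bA_{k-n}\bA_n\!:$. The polynomials in $\Hc_{\alpha,m}$ form the module $\Fs_u\otimes\Fs_{\wt u}$. By a \emph{basis vector} we mean a normalized monomial in the $\bA_{-n},\wt\bA_{-n}$, $n>0$, applied to $|\alpha,m\ra$. With $\bN$ the total level,
\[
\bH^0=\tfrac12\big((\alpha-Q)^2+R^2m^2-Q^2\big)+\bN .
\]
Since $R^2$ is rational, the spectrum $\Sp$ of $\bH^0$ on $\Hc$ lies in $-Q^2/2+\delta\N$ for some $\delta>0$. There are at most $e^{C\la\lambda\ra^{1/2}}$ basis vectors of energy at most $\lambda$. By the Kac determinant formula, if $p'u\notin\Z$ then $\Fs_u$ is the irreducible Verma module of weight $h(u)$.

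For $w=(w_1,\dots,w_n)$, let $\mathsf p_k=\sum_iw_i^k$ and
\begin{gather*}
\bE(w)=\exp\Big(-\beta\sum_{k>0}\frac{\mathsf p_k}k\bA_{-k}\Big)\exp\Big(\beta\sum_{k>0}\frac{\mathsf p_{-k}}k\bA_k\Big),\\
\bV(w)=\prod_{i<j}|w_i-w_j|^{\beta^2}\prod_i|w_i|^{\beta\alpha}e^{\ii\beta Rm\arg w_i}\ \bE(w)\,\wt\bE(\bar w).
\end{gather*}
Thus $\bV(w)$ is the product of $n$ vertex operators $e^{\ii\beta\phi(w_i)}$, and it goes from the sector $(\alpha,m)$ to the sector $(\alpha+n\beta,m)$. The following standard identities hold for matrix coefficients, the first when $|w_j|<|y_i|$ for all $i,j$:
\begin{equation}\label{vertex}
\bE(y)\bE(w)=\prod_{i,j}(1-w_j/y_i)^{2\tau}\,\bE(y,w),\qquad[\bL_k^0,\bV(w)]=\sum_i\partial_{w_i}\big(w_i^{k+1}\bV(w)\big).
\end{equation}
Write $[w]=w_1\cdots w_n$. Let $\nu_n$ be the probability measure on $\T^n$ with density proportional to $\Delta=\prod_{i<j}|w_i-w_j|^{2\tau}$. For $1\leq r<p'$ and $s=u+r\tau\in\Z$, Felder's differential is
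\begin{equation}\label{ddef}
\bd:=\int_{\T^r}[w]^s\,\bE(w)\,\dd\nu_r(w):\ \Fs_u\to\Fs_{u+2r\tau}.
\end{equation}

\subsection{The interacting theory}
Let $V_k=\int_0^{2\pi}e^{\ii k\theta}\bV(e^{\ii\theta})\,\dd\theta$, defined by its matrix coefficients. The operators of \cite{XX} are
\[
\bL_k=\bL_k^0+\tfrac\mu2V_k,\qquad\wt\bL_k=\wt\bL_k^0+\tfrac\mu2V_{-k},\qquad\bH=\bH^0+\mu V_0 .
\]
The spin $\boldsymbol\Pi=\bL_0^0-\wt\bL_0^0$ is self-adjoint, has integer spectrum and commutes with $\bH$. Let $\bK=\bH^0+Q^2$, let $\Dc$ be the domain of $\bK^{1/2}$, and let $\Dc'$ be its dual. We use three known results.
\begin{enumerate}[label=(I\arabic*)]
\item (\cite[Section 8]{GKR}, \cite[Theorems 4.1, 7.5, 7.8]{BCILT}.) Consider a surface with $b$ analytically parametrized boundary circles, a metric equal to $|dz|^2/|z|^2$ near them in these parametrizations, and marked points with charges in $\Lambda$ satisfying $\alpha_j>Q$. Its amplitude lies in $\Hc^{\otimes b}$. Gluing surfaces corresponds to pairing amplitudes, up to a positive constant depending only on the topology and $R$. For $\mu=0$ this remains true when functionals of the field on each piece are inserted.
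\item (\cite[Lemmas 4.3, 4.6, 4.7]{XX}.) The operators $\bL_k^0$ and $V_k$ are bounded from $\Dc$ to $\Dc'$, and the norm of $(\bK+N)^{-1/2}V_0(\bK+N)^{-1/2}$ tends to $0$ as $N\to\infty$. The Hamiltonian is the sectorial operator associated with its form on $\Dc$.
\item (\cite[Theorem 1.1]{XX}, for $f(z)=qz$.) The annulus $\{|q|\leq|z|\leq1\}$, with metric $|dz|^2/|z|^2$ and parametrizations $z$ and $qz$, has amplitude a positive constant times $|q|^{-\cL/12}\bT(q)$, where $\bT(q)=|q|^{\bH}e^{\ii(\arg q)\boldsymbol\Pi}$.
\end{enumerate}
On one sector, $V_k$ is a bounded map from the domain of $\bN^{1/2}$ to its dual, and it does not depend on $\alpha$. So it makes sense for complex $\alpha$, and we keep the notation $\Dc,\Dc'$ in that case.

Identifying $\Hc_{\alpha+\eps,m}$ with $\Hc_{\alpha,m}$ gives \emph{twisted} operators, in which $V_k$ is unchanged:
\begin{equation}\label{twist}
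\bL_k^0(\eps)=\bL_k^0-\eps\bA_k+\tfrac\eps2(\tfrac\eps2-Q)\mathbf 1_{k=0},\qquad\bH(\eps)=\bH+\eps(\alpha-Q)+\tfrac{\eps^2}2 .
\end{equation}
The bilinear form $B(F,G)=\int F(\wt\varphi)\,G(\wt\varphi(-\,\cdot))\,\dd\wt\varphi$ pairs $\Hc_{\alpha,m}$ with $\Hc_{2Q-\alpha,-m}$. The $B$-transposes of $\bA_n$ ($n\neq0$), $\bL^0_k(\eps)$ and $V_k$ are $-\bA_{-n}$, $\bL^0_{-k}(-\eps)$ and $V_{-k}$. The dual $F^\vee$ of a basis vector $F$ is, up to sign, a basis vector of the same energy. We use $B$ to identify Hilbert--Schmidt operators with elements of $\Hc\otimes\Hc$.

\subsection{Building blocks and conformal blocks}
Let the ends of a block $\Pc\subset\hat\C$ be located at $z_1,z_2,z_3$. A hole is the interior of $\psi_j(\D)$, where $\psi_j$ is univalent near $\D$ and $\psi_j(0)=z_j$. At a puncture we set $\psi_j(w)=z_j+v_jw$, where $v_j$ is the unit tangent vector attached to the field. The closed holes are disjoint, so they do not cover the arc from $z_3$ to $z_1$ of the circle through the three points. After a M\"obius transformation we may therefore assume that $z_1<z_2<z_3$ are real, and that all closed holes and punctures lie in the open unit disk. We fix determinations of $\arg\psi_j'(0)$ and $\arg q_e$. The coordinates at the two holes of a cut $e$ are related by $ww'=q_e$.

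For a vector field $\mathrm v(y)\partial_y$ holomorphic on $\hat\C\setminus\{z_1,z_2,z_3\}$, let
\[
\bL(\mathrm v)=\sum_{j=1}^3\operatorname*{Res}_{w=0}\ \frac{\mathrm v(\psi_j(w))}{\psi_j'(w)}\Big(\sum_kL_k^{(j)}w^{-k-2}-\frac{\cL}{12}\{\psi_j,w\}\Big).
\]
It acts on a product of three highest weight or Fock modules, and $\{\cdot,\cdot\}$ is the Schwarzian derivative. It is classical that the forms on a product of three Verma modules which vanish on the ranges of all $\bL(\mathrm v)$ make up a line, and are determined by their value on the highest weight vectors. Let $\omega_\Pc$ be the one with value
\[
\prod_j\psi_j'(0)^{h_j}\ (z_2-z_1)^{h_3-h_1-h_2}(z_3-z_1)^{h_2-h_1-h_3}(z_3-z_2)^{h_1-h_2-h_3}.
\]
Let $\mathsf C_{h,N}$ be the tensor inverse to the Shapovalov form at weight $h$ and level $N$. The conformal block is the series
\begin{equation}\label{block}
\mathcal F_{\ba,\bm}(\bq)=\sum_{(N_e)}\ \prod_eq_e^{h_e+N_e-\cL/24}\ \Big(\bigotimes_\Pc\omega_\Pc\Big)\Big(\bigotimes_e\mathsf C_{h_e,N_e}\Big),
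\end{equation}
where every end has weight $h(u)$ and highest weight vectors are placed at the punctures. We define $\wt\omega_\Pc$ and $\wt{\mathcal F}$ in the same way, from the conjugate coordinates and the weights $h(\wt u)$.

\section{Spectrum and wave operators}\label{sec:spec}

\begin{prop}\label{prop:spec}
Part \emph{(1)} of Theorem \ref{thmA} holds. If $\bP_\lambda$ is the Riesz projector of $\bH$ at $\lambda\in\Sp$, then $\bP_\lambda$ and $(\bH-\lambda)\bP_\lambda$ have trace norm $e^{o(\lambda)}$. For every $t>0$, we have $e^{-t\bH}=\sum_\lambda e^{-t\bH}\bP_\lambda$ in trace norm.
\end{prop}
\begin{proof}
Put $\mathbf M=\mu\bK^{-1/2}V_0\bK^{-1/2}$ and $\mathbf D_z=\bK(\bH^0-z)^{-1}$. On $\Hc_{\alpha,m}$ we have $\bK\geq(\alpha-Q)^2/2$. By (I2), the norm of $\mathbf M$ on this sector therefore tends to $0$ as $|\alpha|\to\infty$, uniformly in $m$.

Fix $\eta>0$ and let $\operatorname{dist}(z,\Sp)\geq\eta$. The norm of $\mathbf M\mathbf D_z$ on $\Hc_{\alpha,m}$ is at most $C\la z\ra$, and it is at most $1/2$ if $|\alpha|\geq C\la z\ra^{1/2}$. This operator shifts $\alpha$ by $\beta$. So the norm of its $n$-th power is the supremum of the norms on the sectors, and each of these is bounded by a product of $n$ factors of which at most $C\la z\ra^{1/2}$ exceed $1/2$. Hence the series
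\[
(\bH-z)^{-1}=\bK^{-1/2}\mathbf D_z\sum_{n\geq0}(-\mathbf M\mathbf D_z)^n\,\bK^{-1/2}
\]
converges to a compact operator, and
\begin{equation}\label{resolvent}
\|(\bH-z)^{-1}\|\leq\exp\big(C\la z\ra^{1/2}\log\la z\ra\big).
\end{equation}
The convergence is locally uniform in $\mu$. So $\bP_\lambda$ is continuous in $\mu$, and has the same rank as for $\mu=0$. This rank is $e^{o(\lambda)}$, and \eqref{resolvent} gives the bounds on the trace norms.

Finally, $e^{-t\bH}$ is the Cauchy integral of $e^{-tz}(z-\bH)^{-1}$ over the boundary of a sector of $\C$. Cut this sector by vertical segments at distance at least $\delta/2$ from $\Sp$. By \eqref{resolvent}, their contributions tend to zero at infinity, and the residue at $\lambda$ has trace norm $e^{-t\lambda+o(\lambda)}$. This gives the expansion. Letting $t\to0$ shows that $\Vc$ is dense.
\end{proof}

For a basis vector $F\in\Hc_{\alpha,m}$ with $\bH^0F=EF$, define
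\begin{equation}\label{Wdef}
\bW_0F=F,\qquad\bW_nF=-\mu(\bH^0-E)^{-1}V_0\bW_{n-1}F\ \in\Hc_{\alpha+n\beta,m}.
\end{equation}
On the last sector, $\bH^0-E$ equals $\bN+n\beta\alpha$ plus a real constant. So $\bW_nF$ is a $\Dc$-valued meromorphic function of $\alpha\in\C$ with real poles.

\begin{lem}\label{lem:W}
If $\Re\alpha$ is large enough, depending on $F$, then
\begin{equation}\label{Wint}
\bW_nF=\frac{(-\mu)^n}{n!}\int_{\D^n}\bV(w)F\,\dd w
\end{equation}
as a Bochner integral in $L^2(\dd\varphi)$. As meromorphic functions of $\alpha$, we have
\begin{equation}\label{inter}
\bL_k^0\bW_n-\bW_n\bL_k^0=-\tfrac\mu2V_k\bW_{n-1}.
\end{equation}
\end{lem}
\begin{proof}
The coherent state $\bE(w)\wt\bE(\bar w)1$ has norm $\prod_{i,j}|1-w_i\bar w_j|^{-\beta^2/2}$. It is an eigenvector of each annihilation operator, with an eigenvalue bounded on $\D^n$. So a fixed polynomial in the creation operators increases its norm by at most a constant factor. Since $|w_i-w_j|\leq|1-w_i\bar w_j|$, for $F$ of level $N$ we get
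\[
\|\bV(w)F\|\leq C\prod_i|w_i|^{\beta\Re\alpha-N}(1-|w_i|^2)^{-\beta^2/2}.
\]
This is integrable for large $\Re\alpha$, because $\beta^2<2$. Call $\bW_n'F$ the right side of \eqref{Wint}. By \eqref{vertex} and Stokes' formula, for every polynomial $G$,
\[
\la(\bL_k^0\bW_n'-\bW_n'\bL_k^0)F,G\ra=-\frac\mu2\,\frac{(-\mu)^{n-1}}{(n-1)!}\int_0^{2\pi}e^{\ii k\theta}\int_{\D^{n-1}}\la\bV(e^{\ii\theta},w)F,G\ra\,\dd w\,\dd\theta .
\]
Assume by induction that $\bW'_{n-1}F=\bW_{n-1}F$, so that this vector lies in $\Dc$. For $\varrho<1$, the composition rule in \eqref{vertex} shows that $-\frac\mu2\la V_k\varrho^{\bN}\bW_{n-1}F,G\ra$ is a fixed power of $\varrho$ times the right side with $\bV(e^{\ii\theta},\varrho w)$ in place of $\bV(e^{\ii\theta},w)$. Letting $\varrho\to1$, the right side equals $-\frac\mu2\la V_k\bW_{n-1}F,G\ra$.

Adding the holomorphic and antiholomorphic identities for $k=0$ shows that $\bW_n'F$ satisfies \eqref{Wdef}. This proves \eqref{Wint} and \eqref{inter} for large $\Re\alpha$, and \eqref{inter} follows for all $\alpha$ by continuation.
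\end{proof}

Let $\bW_n(\eps)$ be the twisted version of $\bW_n$, and set $\bW(\eps)=\sum_n\bW_n(\eps)$ on $\Vc^0$. As in the proof of Proposition \ref{prop:spec}, for bounded $\eps$ and large $n$ each step of \eqref{Wdef} divides the $\Dc$-norm by at least two. So $\bW(\eps)F$ is meromorphic with values in $\Dc$, and \eqref{inter} reads
\begin{equation}\label{inter2}
\bL_k(\eps)\bW(\eps)=\bW(\eps)\bL_k^0(\eps).
\end{equation}

\begin{lem}\label{lem:prop}
Let $h_F(\eps),\wt h_F(\eps)$ be the eigenvalues of $\bL_0^0(\eps),\wt\bL_0^0(\eps)$ on a basis vector $F$. The sum
\[
\bT_\lambda(q,\eps):=\sum_{F:\ \bH^0F=\lambda F}q^{h_F(\eps)}\bar q^{\,\wt h_F(\eps)}\ \bW(\eps)F\otimes\bW(-\eps)F^\vee\ \in\Hc\otimes\Hc
\]
is holomorphic at $\eps=0$, where it equals $\bT(q)\bP_\lambda$.
\end{lem}
\begin{proof}
The family $\bH(\eps)$ is holomorphic of type (B) \cite[Chapter VII]{Kato}. So its Riesz projector $\bP_\lambda(\eps)$ for a small circle around $\lambda$ is holomorphic near $0$ and has constant rank. Its transpose is $\bP_\lambda(-\eps)$.

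For small $\eps\neq0$, the vectors $\bW(\eps)F$ in the sum are eigenvectors of $\bH(\eps)$, with eigenvalues $\lambda+\eps(\alpha_F-Q)+\eps^2/2$. They are independent by triangularity, so they form a basis of the range of $\bP_\lambda(\eps)$. For two basis vectors of energy $\lambda$, we claim that $B(\bW(\eps)F,\bW(-\eps)G)=B(F,G)$. If $\alpha_F+\alpha_G=2Q$, only the terms with $n=0$ can pair. Otherwise the two eigenvalues differ, and both sides vanish. It follows that
\[
\bT_\lambda(q,\eps)=|q|^{\bH(\eps)}e^{\ii(\arg q)(\boldsymbol\Pi+\eps Rm)}\bP_\lambda(\eps).
\]
Only finitely many windings $m$ occur, so this is holomorphic at $0$.
\end{proof}

\section{Amplitudes of building blocks}\label{sec:three}

\subsection{Coulomb gas representation}
Fix a block $\Pc$ with at least one hole, and charges $\ba\in\C^3$, $\bm\in\Z^3$ with $\sum m_j=0$. We view the amplitude $\Ac_\Pc$ as a multilinear form on states $F_j$ at the holes, the boundary fields being read in the coordinates $\psi_j$. At a puncture we put $F_j=|\alpha_j,m_j\ra$.

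Given $x=(x_1,\dots,x_n)\in\Pc^n$, let $(y_l,\alpha_l,m_l)$ run over the triples $(z_j,\alpha_j,m_j)$ and $(x_i,\beta,0)$. With $\arg(z_j-z_{j'})\in\{0,\pi\}$, set
\[
\Kc(x)=\prod_j\psi_j'(0)^{h(u_j)}\,\overline{\psi_j'(0)}^{\,h(\wt u_j)}\ \prod_{l\neq l'}|y_l-y_{l'}|^{(\alpha_l\alpha_{l'}+R^2m_lm_{l'})/2}\,e^{\ii R\alpha_lm_{l'}\arg(y_l-y_{l'})}.
\]
Let $X$ be the Gaussian free field with covariance $G(x,y)=\log\frac{|x|_+|y|_+}{|x-y|}$, where $|x|_+=\max(1,|x|)$. For a hole $j$, let $X^j$ be the mean-zero part of $X\circ\psi_j|_\T$, and let $f_x^j$ be the mean-zero part of the function on $\T$
\[
\sum_l\big(-\ii\alpha_l\log|\psi_j-y_l|+Rm_l\arg(\psi_j-y_l)\big)-Rm_j\theta+\ii Q\log|\psi_j'| .
\]
For polynomials $F_j\in\Hc_{\alpha_j,m_j}$, define
\[
\Omega(F;x)=\Kc(x)\,\E\prod_{\text{holes }j}F_j(X^j+f_x^j).
\]
We will need to vary the three electric charges independently. So let $\kappa=\beta(\sum\alpha_j+n\beta-2Q)$, and fix a smooth $\rho>0$ on $\C$, equal to $1$ on $\D$ and to $1/|x|$ near infinity. Write $\rho^\kappa=\prod_i\rho(x_i)^\kappa$ and
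\[
\Ic_n(F)=\frac{(-\mu)^n}{n!}\int_{\Pc^n}\Omega(F;x)\,\rho^\kappa\,\dd x .
\]

\begin{lem}\label{lem:amp}
Let the charges lie in $\Lambda$, with $\alpha_j>Q$ at the punctures. Then $\Ac_\Pc(F)=0$ unless they are neutral, in which case
\[
\Ac_\Pc(F)=Z_\Pc\,\sigma_\Pc(\bm)\,\Ic_n(F),\qquad n=\Big(2Q-\sum\alpha_j\Big)/\beta .
\]
Here $Z_\Pc>0$ is independent of $\mu,\ba,\bm$, and $\sigma_\Pc(\bm)$ has modulus one and is independent of $\mu,\ba$.
\end{lem}
\begin{proof}
Fill each hole with a disk that carries no potential and has the field $V_{(\alpha_j,m_j)}$ at its center. Give it a rotation invariant metric, equal to $|dw|^2$ near $0$ and to $|dw|^2/|w|^2$ near $\T$. The amplitude of this disk is $|\alpha_j,m_j\ra$ times a positive constant and a phase depending only on $m_j$. We now apply free field gluing (I1), as in the proof of \cite[Proposition 3.1]{XX}. Up to such factors, $\Ac_\Pc(F)$ is the $\mu=0$ path integral on the sphere of
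\[
\prod_jV_{(\alpha_j,m_j)}(z_j)\ \prod_jF_j\ \exp\Big(-\mu\int_\Pc e^{\ii\beta\phi}\,\dd v_g\Big),
\]
where $F_j$ is evaluated on the mean-zero part of $\phi\circ\psi_j|_\T-Rm_j\theta$. This vanishes unless $\sum m_j=0$. The integral over the constant mode selects the term of order $n$ of the exponential.

Write the metric of the sphere as $e^{\chi}|dy|^2$, and take $R\sum m_j\,d\arg(y-z_j)$ as the magnetic form. The Cameron--Martin formula shifts the field by $-\ii\sum_l\alpha_l\log|y-y_l|-\ii Q\chi/2$, up to a constant. Since $\chi\circ\psi_j=-2\log|\psi_j'|$ on $\T$, this shift and the magnetic form together produce $f_x^j$. The Gaussian normalization and the magnetic energy give a constant times
\[
\prod_{l<l'}|y_l-y_{l'}|^{\alpha_l\alpha_{l'}+R^2m_lm_{l'}}\prod_le^{-(h(u_l)+h(\wt u_l))\chi(y_l)/2}.
\]
Here $e^{-\chi(z_j)}=|\psi_j'(0)|^2$ and $e^{-\chi(x_i)}\dd v_g(x_i)=\dd x_i$, so we obtain $|\Kc(x)|\,\dd x$. Evaluating the electric fields on the magnetic form gives the phase of $\Kc(x)$, multiplied by $e^{\ii QR\sum m_j\arg\psi_j'(0)}$. We collect in $\sigma_\Pc(\bm)$ this last factor, the phases of the disks, and the regularized curvature term of the magnetic form.
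\end{proof}

The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:bound}
The forms $\Omega(\cdot\,;x)$, for distinct interior points $x_i$, and $\Ic_n$ have $L^2$ kernels. The kernel of $\Ic_n$ is holomorphic in $\ba$ on the set where $\Re\alpha_j>Q$ at the punctures. If $n$ is fixed, $\kappa=0$, $|\Im\alpha_j|\leq1$, and the charges at the punctures stay bounded, then
\[
\|\Ic_n\|\leq e^{C(1+|\ba|+|\bm|)}.
\]
\end{lem}

We record three properties of $\Omega$. Let $J(w)=-2\sum\bA_nw^{-n-1}$. The monomials in the $-2\bA_{-n}$ are the Wick products of the variables $2\ii n\varphi_n$. So Wick's theorem identifies $\Omega$ with the usual correlator of the Heisenberg vertex algebra, with $F_j$ inserted at $z_j$ in the coordinate $\psi_j$ (see \cite{FBZ}). Explicitly, $J(y)$ has mean $\sum_l(\alpha_l+m_lR)/(y-y_l)$ and contraction $2/(y-y')^2$, and it transforms into $\psi'J\circ\psi-Q\psi''/\psi'$. This description also defines $\Omega$ for descendants at the punctures.

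First, $\Omega/\Kc$ is a polynomial in the $\alpha_j$, the $(x_i-z_j)^{-1}$ and the $(\bar x_i-z_j)^{-1}$. In particular, $\Omega$ extends to points $x_i$ in the holes.

Second, the operator product expansion holds: for $w$ in the open polydisk,
\begin{equation}\label{ope}
\Omega(\bV(w)F_1,F_2,F_3;x)=\prod_i|\psi_1'(w_i)|^2\ \Omega\big(F;x,\psi_1(w)\big),
\end{equation}
and likewise in several holes at once. For primary states this is a Gaussian integral, and both sides obey the same rule for the insertion of currents.

Third, consider the insertion of the stress tensor $\frac14:\!J^2\!:+\frac Q2\partial J$. At $x_i$ it has the singularity of a primary field of weight one. If $J=a/y+a'/y^2+\cdots$ at infinity, it equals $(a-2Q)\big(\frac a{4y^2}+\frac{a'}{2y^3}\big)+O(y^{-4})$, and $a-2Q=\kappa/\beta$. The residue theorem therefore gives the Ward identity
\begin{equation}\label{ward}
\Omega(\bL(\mathrm v)F;x)\rho^\kappa+\sum_i\partial_{x_i}\big(\mathrm v(x_i)\,\Omega(F;x)\rho^\kappa\big)=\kappa\,\Omega'(x)\rho^\kappa .
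\end{equation}
Here $\bL(\mathrm v)$ acts through the $\bL^0_k$, and $\Omega'$ collects the residue at infinity and the derivatives of $\rho$. It has singularities of the same type as $\Omega$, with at most one more factor $x_i$ at infinity.

\subsection{Structure constants}
For polynomial states, set
\begin{equation}\label{Sn}
\Sc_n(F)=\sum_{n_0+n_1+n_2+n_3=n}\Ic_{n_0}(\bW_{n_1}F_1,\bW_{n_2}F_2,\bW_{n_3}F_3),
\end{equation}
with $n_j=0$ at the punctures. All terms have the same $\kappa$. The sum is meromorphic in $\ba$, with poles only where the charge of a hole lies in a discrete set of real numbers.

\begin{prop}\label{prop:three}
On the plane $\kappa=0$ we have the identity of meromorphic functions
\[
\Sc_n=C(\ba,\bm)\ \omega_\Pc\otimes\wt\omega_\Pc,
\]
where generic Fock modules are identified with Verma modules. In particular, $\Sc_n$ vanishes on this plane if $n\geq p'$.
\end{prop}
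\begin{proof}
\emph{Step 1: filling the holes.} Let $\Re\alpha_j$ be large at the holes, with no condition on $\kappa$. By \eqref{Wint} and \eqref{ope}, $\bW_{n_j}$ amounts to integrating $n_j$ points over the hole $j$. Hence
\begin{equation}\label{whole}
\Sc_n(F)=\frac{(-\mu)^n}{n!}\int_{\C^n}\Omega(F;x)\,\rho^\kappa\,\dd x .
\end{equation}
From now on we study the right side, allowing descendants at all three points.

\emph{Step 2: continuation.} Blow up $\hat\C^n$ along the loci where a group of points collide, either with each other or with one of $z_1,z_2,z_3,\infty$, as in \cite{FM}. Locally the integrand becomes a smooth function times a monomial $\prod t_k^{a_k}\bar t_k^{\,\wt a_k}$ with $a_k-\wt a_k\in\Z$. For a group of $l$ points at $z_j$,
\[
a_k+\wt a_k\in l\beta\alpha_j+2\tau l(l-1)+\Z .
\]
The other exponents do not depend on $\ba$, and they are in the integrable range for $\Re\tau>0$. Taylor expansion of the smooth factor continues the integral meromorphically in $\ba$. Each polar hyperplane involves exactly one $\alpha_j$. If $F_j$ is primary, none of the hyperplanes involving $\alpha_j$ meets $\{\Re\alpha_j>Q\}$, because $\beta Q>-2$. So \eqref{whole} can be restricted to $\kappa=0$. The same argument applies to $\Omega'$. For primary states it also gives a joint continuation in $(u_1,u_2,u_3,\tau)$ on $\Re\tau>0$, the integers $u_j-\wt u_j$ being fixed.

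\emph{Step 3: invariance.} Integrate \eqref{ward} over $\C^n$ with all $\Re\alpha_j$ large. The total derivatives integrate to zero, since $\mathrm v(x_i)\Omega\rho^\kappa=O(|x_i|^{-2})$ at infinity. Continue to a generic point of the plane $\kappa=0$. There the right side vanishes, so $\Sc_n\circ\bL(\mathrm v)=0$. The antiholomorphic identity holds as well, so $\Sc_n$ is a multiple of $\omega_\Pc\otimes\wt\omega_\Pc$.

\emph{Step 4: the constant.} The condition $\kappa=0$ means that $\sum u_j=\sum\wt u_j=1-(2n+1)\tau$. Write $x^{a|\wt a}=x^a\bar x^{\wt a}$. When $\tau>0$ is small and all $\Re(u_j+\wt u_j)>0$, the complex Selberg integral \cite[Corollary 1.3]{Ner} states that
\begin{multline*}
\frac1{n!}\int_{\C^n}\prod_ix_i^{u_1+\tau-1|\wt u_1+\tau-1}(1-x_i)^{u_2+\tau-1|\wt u_2+\tau-1}\prod_{i<i'}|x_i-x_{i'}|^{4\tau}\,\dd x\\
=(-1)^{n(u_3-\wt u_3)}\frac{\pi^n}{\gamma(\tau)^n}\prod_{l=1}^n\Bigg(\gamma(l\tau)\prod_{j=1}^3\frac{\Gamma(u_j+l\tau)}{\Gamma(1-\wt u_j-l\tau)}\Bigg).
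\end{multline*}
The M\"obius map sending $(z_1,z_2,z_3)$ to $(0,1,\infty)$ reduces $\int\Kc(x)\,\dd x$ to this integral. It contributes the sign $(-1)^{n(u_1-\wt u_1)}$, and it turns the powers of $|z_j-z_{j'}|$ into those of $\omega_\Pc\otimes\wt\omega_\Pc$. The two signs multiply to $(-1)^{n\beta Rm_2}$. The phase of $\Kc$ supplies $e^{\ii\pi R\sum_{j<j'}\alpha_jm_{j'}}$. By Step 2 the result continues to our value of $\tau$, and it is \eqref{Cdef}.

If $n\geq p'$, then \eqref{Cdef} contains the factor $\gamma(p'\tau)=\gamma(p)=0$.
\end{proof}

\section{Jordan blocks and the Virasoro representation}\label{sec:jordan}

\subsection{Uniqueness of screening operators}
Let $\Rs_n$ be the algebra of symmetric Laurent polynomials in $w_1,\dots,w_n$. It is generated by the $\mathsf p_k$, $k\neq0$. The matrix coefficient of $\bE(w)$ between the monomials $\prod\bA_{-k_i}$ and $\prod\bA_{-l_j}$ is a nonzero multiple of $\prod\mathsf p_{-k_i}\prod\mathsf p_{l_j}$, plus products with fewer factors. So these coefficients span $\Rs_n$. Applying a linear form $\ell$ on $\Rs_n$ to each coefficient gives a matrix $\ell(\bE)$, which we regard as going from $\Fs_u$ to $\Fs_{u+2n\tau}$.

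\begin{lem}\label{lem:unique}
Let $u\in\mathbb R$, $s=u+n\tau$ and $\ell\neq0$. Then $\ell(\bE)$ commutes with all $\bL_k^0$ if and only if $s\in\Z$ and $\ell$ is proportional to $f\mapsto\int[w]^sf\,\dd\nu_n$.
\end{lem}
\begin{proof}
In the variables $w_j=e^{\ii\theta_j}$, the identity \eqref{vertex} reads $[\bL_k^0,\bE]=D_k\bE$, where
\[
D_kf=-\ii\,[w]^{-s}\Delta^{-1}\sum_j\partial_{\theta_j}\big(w_j^k\,\Delta\,[w]^sf\big).
\]
So $\ell(\bE)$ commutes with the $\bL_k^0$ exactly when $\ell$ vanishes on the ranges of all the $D_k$. For $s\in\Z$, the stated form has this property, by integration by parts.

For the converse, consider the Sutherland operator
\[
\mathcal Lf=[w]^{-s}\Delta^{-1}\sum_j\partial_{\theta_j}\big(\Delta\,\partial_{\theta_j}([w]^sf)\big)=\sum_j(\partial_{\theta_j}+\ii s)^2f+\tau\sum_{i<j}\cot\tfrac{\theta_i-\theta_j}2\,(\partial_{\theta_i}-\partial_{\theta_j})f .
\]
Since $f$ is a polynomial in the power sums, $(\partial_{\theta_j}+\ii s)f=\sum_kw_j^kf_k$ with $f_k\in\Rs_n$ independent of $j$. Thus $\mathcal Lf=\ii\sum_kD_kf_k$, and $\ell$ vanishes on the range of $\mathcal L$.

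The operator $\mathcal L$ preserves each finite-dimensional subspace of $\Rs_n$ defined by a bound on the absolute values of the exponents. It is symmetric in $L^2(\nu_n)$, with $\la\mathcal Lf,f\ra=-\int|\nabla([w]^sf)|^2\,\dd\nu_n$. Hence $\Rs_n=\ker\mathcal L\oplus\mathcal L\Rs_n$. The kernel is $\C[w]^{-s}$ if $s\in\Z$, and is zero otherwise.
\end{proof}

In particular, $\bd$ is nonzero and commutes with the $\bL_k^0$. By \eqref{vertex}, $\bE(y)\bd$ is obtained by applying to the coefficients of $\bE(y,w)$ the linear map
\begin{equation}\label{partial}
\Rs_n\to\Rs_{n-r},\qquad f\mapsto\int_{\T^r}[w]^s\prod_{i,j}(1-w_j/y_i)^{2\tau}f(y,w)\,\dd\nu_r(w).
\end{equation}
By homogeneity, only finitely many terms of the expansion in the $w_j/y_i$ contribute.

The target of a resonant sector is resonant, with $p'-r$ in place of $r$. By \eqref{partial}, $\bd\circ\bd$ has the form $\ell(\bE)$ with $n=p'$. Since $u+p'\tau=s+p-r\tau\notin\Z$, the lemma recovers Felder's relation $\bd\circ\bd=0$.

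\subsection{The singularity of the wave operator}
The operator $\bL_k^0(\eps)$ acts only on the first Fock factor. Applying $\bd\circ\bd=0$ in the second factor gives $\bS^2=\bS\bL_k^0(\eps)\bS=0$. Also $\bS$ commutes with $\bL_k^0$. By \eqref{twist},
\begin{equation}\label{conj}
(1+\bS/\eps)\,\bL_k^0(\eps)\,(1-\bS/\eps)=\bL_k^0(\eps)+[\bA_k,\bS].
\end{equation}
Define $\bU(\eps)=\bW(\eps)(1-\bS/\eps)$. The component that raises the charge by $n\beta$ is
\[
\bU_n(\eps)=\bW_n(\eps)-\eps^{-1}\bW_{n-r}(\eps)\bS,
\]
where terms with a negative index are zero. This makes sense on every sector with $\alpha$ real. From \eqref{inter2} and \eqref{conj} we get, component by component,
\begin{equation}\label{Uinter}
\bL_k(\eps)\bU(\eps)=\bU(\eps)\big(\bL_k^0(\eps)+[\bA_k,\bS]\big).
\end{equation}

\begin{prop}\label{prop:reg}
For all $(\alpha,m)\in\mathbb R\times\Z$, all polynomials $F\in\Hc_{\alpha,m}$ and all $n$, the function $\bU_n(\eps)F$ is holomorphic at $\eps=0$.
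\end{prop}
\begin{proof}
We argue by induction on $n$, for all sectors at once. The case $n=0$ is trivial.

\emph{Step 1: the residue is an intertwiner.} The $n$-th component of \eqref{Uinter} is
\[
\bL_k^0(\eps)\bU_n(\eps)-\bU_n(\eps)\bL_k^0(\eps)=-\tfrac\mu2V_k\bU_{n-1}(\eps)+\bU_{n-r}(\eps)[\bA_k,\bS].
\]
The right side is holomorphic at $0$ by induction. Add the two identities with $k=0$. For basis vectors $F,G$ of energies $E_F,E_G$, we find that $(E_G-E_F+n\beta\eps)\la\bU_n(\eps)F,G\ra$ is holomorphic. So the pole is at most simple. By the displayed identity, the residue $\bX$ commutes with all $\bL_k^0$ and $\wt\bL_k^0$.

\emph{Step 2: the residue is determined by one number.} By \eqref{Wint}, the matrix coefficients of $\bW_n(\eps)$ are obtained by applying to those of $\bE$ and $\wt\bE$ a bilinear form on $\Rs_n$. This form is the meromorphic continuation of
\[
(f,\wt f)\mapsto\frac{(-\mu)^n}{n!}\int_{\D^n}\prod_{i<j}|w_i-w_j|^{4\tau}\ \big|[w]\big|^{\beta\eps}\,[w]^{u+\tau-1|\wt u+\tau-1}f(w)\wt f(\bar w)\,\dd w .
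\]
By \eqref{partial}, $\bW_{n-r}(\eps)\bS$ also comes from a bilinear form on $\Rs_n$. Hence $\bX$ comes from a bilinear form $\ell$. Apply Lemma \ref{lem:unique} in each variable. If $u+n\tau\notin\Z$, then $\bX=0$. Otherwise
\[
\ell(f,\wt f)=\zeta\int[w]^{u+n\tau}f\,\dd\nu_n\ \int[w]^{\wt u+n\tau}\wt f\,\dd\nu_n
\]
for some $\zeta\in\C$. In both terms of $\bU_n(\eps)$, adding integers to $u$ and $\wt u$ amounts to multiplying $f$ and $\wt f$ by powers of $[w]$. So $\zeta$ depends only on $n$, and we may compute it for $u=\wt u=-n\tau$. This means $m=0$ and $\alpha=Q-n\beta/2$. In that sector, $\bX|\alpha,0\ra=\zeta\,|\alpha+n\beta,0\ra$.

\emph{Step 3: the number vanishes.} Take a block with three holes, $\bm=0$, and
\[
\alpha_1=\alpha+\eps,\qquad\alpha_2=\ii,\qquad\alpha_3=2Q-n\beta-\alpha_1-\alpha_2 .
\]
Let $F_j=|\alpha_j,0\ra$. By \eqref{Sn},
\begin{equation}\label{key}
\sum_{n_0+\dots+n_3=n}\Ic_{n_0}\big(\bU_{n_1}(\eps)F_1,\bW_{n_2}F_2,\bW_{n_3}F_3\big)=\Sc_n(F_1,F_2,F_3)-\eps^{-1}\Sc_{n-r}(\bS F_1,F_2,F_3).
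\end{equation}
Since $\alpha_2$ and $\alpha_3$ are not real, only the term $n_1=n$ on the left can have a pole at $\eps=0$. The charges $\alpha$ and $\alpha+n\beta=2Q-\alpha$ have the same weight. So the residue of the left side is $\zeta\varpi$, where $\varpi\neq0$ is the value of $\omega_\Pc\otimes\wt\omega_\Pc$ on the highest weight vectors at $\eps=0$.

Suppose $n\geq p'$. Either $p'$ divides $n$ and $\bS F_1=0$, or $r\equiv n\pmod{p'}$ and $n-r\geq p'$. In both cases the right side of \eqref{key} vanishes identically, by Proposition \ref{prop:three}. So $\zeta=0$.

Suppose $n<p'$. Then $r=n$ and $\bS|\alpha,0\ra=b_r|\alpha+r\beta,0\ra$, so $\zeta=\operatorname{Res}_{\eps=0}C(\ba,0)-b_r$. We have $u_1=-r\tau+\beta\eps/2$, and $u_2+u_3=1-(r+1)\tau$ at $\eps=0$. Since $\gamma(x)\gamma(1-x)=1$, the factors of \eqref{Cdef} that contain $u_2$ and $u_3$ cancel at $\eps=0$. Using $\gamma(x)\gamma(-x)=-x^{-2}$, we obtain
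\[
\operatorname*{Res}_{\eps=0}C(\ba,0)=\frac2\beta\Big(\frac{-\pi\mu}{\gamma(\tau)}\Big)^r\gamma(r\tau)\prod_{l=1}^{r-1}\gamma(l\tau)\gamma(-l\tau)=b_r .
\]
So $\zeta=0$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Part (1) is Proposition \ref{prop:spec}.

(2) For $F\in\Vc^0$, the function $\bU(\eps)F$ is meromorphic with values in $\Dc$, and all its components are holomorphic at $0$. So it is holomorphic at $0$. Put $\bU=\bU(0)$. It is injective, being the identity plus terms that raise the charge. By \eqref{Uinter},
\[
\bL_k\bU=\bU(\bL_k^0+[\bA_k,\bS]),\qquad\bH\bU=\bU(\bH^0+\bS'),
\]
where $\bS'=[\bA_0+\wt\bA_0,\bS]$ equals $-r\beta\bS$ on a resonant sector. The right side of the second identity takes values in $\Hc$, so $\bU F$ lies in the domain of $\bH$.

The operator $\bS'$ commutes with $\bH^0$ and has square zero. Hence $\bU$ maps $\ker(\bH^0-\lambda)$ into $\ker(\bH-\lambda)^2$. By the equality of multiplicities, the image is the whole generalized eigenspace. So $\bU$ is a bijection onto $\Vc$. The Virasoro relations follow by letting $\eps\to0$ in \eqref{conj}.

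(3) We have just seen that $(\bH-\lambda)^2\bP_\lambda=0$. The blocks of size two are counted by the character of the range of $\bS'$. For $\mu\neq0$ we have $b_r\neq0$, because $r\tau\notin\Z$. Distinct resonant sectors have distinct targets. So it remains to show that the range of $\bd$ on $\Fs_{r,s}:=\Fs_{s-r\tau}$ has character $\chi_{r,s}$.

We use Felder's theorem: the complex
\[
\cdots\to\Fs_{p'-r,s-p}\xrightarrow{\ \bd\ }\Fs_{r,s}\xrightarrow{\ \bd\ }\Fs_{p'-r,s+p}\to\cdots
\]
is exact at $\Fs_{r,s}$ unless $0<s<p$. See \cite{Fel} and \cite[Section 4.3]{TW}, and \cite[Section 2.3]{CRW} for $p=1$. The screening operators in these references are nonzero multiples of $\bd$, by Lemma \ref{lem:unique}.

If $s\geq0$, the range is resolved by the terms to the right of $\Fs_{r,s}$. If $s\leq0$, it is resolved by $\Fs_{r,s}$ and the terms to its left. In both cases the successive values of $|u|$ are
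\[
|s|+r\tau,\qquad|s|-r\tau+2p,\qquad|s|+r\tau+2p,\qquad\dots
\]
The alternating sum of the corresponding Fock characters is $\chi_{r,s}$.
\end{proof}

\section{Conformal bootstrap}\label{sec:boot}

By (I1) and (I3), there is a constant $Z'>0$ such that
\begin{equation}\label{glue}
\mathcal G(\bq)=Z'\prod_e|q_e|^{-\cL/12}\ \Big(\bigotimes_\Pc\Ac_\Pc\Big)\Big(\bigotimes_e\bT(q_e)\Big).
\end{equation}
The right side is continuous in each $\bT(q_e)$ for the Hilbert--Schmidt norm.

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) Let $\bP_{h,\wt h}$ be $\bP_{h+\wt h}$ composed with the orthogonal projection onto spin $h-\wt h$. Proposition \ref{prop:spec} and Theorem \ref{thmA}(3) give
\[
\bT(q)=\sum_{h,\wt h}q^h\bar q^{\,\wt h}\,\big(1+(\bH-h-\wt h)\log|q|\big)\bP_{h,\wt h}.
\]
At energy $\lambda$ there are $O(\la\lambda\ra)$ terms, each of trace norm at most $|q|^\lambda e^{o(\lambda)}$. Substituting in \eqref{glue} proves (1).

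(2) Summing the neutrality conditions shows that, for every labelling, the integers $n$ of the blocks add up to
\[
n_\Sigma=\Big((2-2\,\mathrm{genus})Q-\sum_j\alpha_j\Big)/\beta .
\]
Choose $\eps_0$ so that the following hold for $0<|\eps|\leq\eps_0$.
\begin{enumerate}[label=(\alph*)]
\item At every end, $|\eps\xi|\leq1$ and $|n_\Sigma\beta\eps\xi|\leq\delta/2$.
\item At every puncture, $\Re(\alpha_j+\eps\xi)>Q$.
\item At every hole, $p'(u+\beta\eps\xi/2)\notin\Z$ for all charges in $\Lambda$.
\end{enumerate}
Condition (c) can be met because the values of $u$ on $\Lambda$ are rationals with a common denominator.

\emph{Step 1: the terms of the series.} Fix a labelling. For each cut $e$, put a basis vector $F_e$ of the corresponding sector at one of its holes, and $F_e^\vee$ at the other. Let $\lambda_e$ be the untwisted energy of $F_e$, and let $\xi_e$ be the twist at the first hole. Consider
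\begin{equation}\label{term}
\prod_eq_e^{h_{F_e}(\eps\xi_e)}\bar q_e^{\,\wt h_{F_e}(\eps\xi_e)}\ \prod_\Pc\sigma_\Pc(\bm_\Pc)\,\Sc_{n}(F_\Pc),
\end{equation}
where $F_\Pc$ denotes the states at the ends of $\Pc$, and $\Sc_n$ is taken at the charges $\ba_\Pc+\eps\bxi_\Pc$. These charges are still neutral, with the same $n$.

By (c), the Fock modules at the holes are irreducible Verma modules. On them, $B$ is the product of the two Shapovalov forms, since it transposes $\bL_k^0$ into $\bL_{-k}^0$. So the sum of the $F_e\otimes F_e^\vee$ at fixed levels is $\mathsf C_{h,N}\otimes\mathsf C_{\wt h,\wt N}$. By Proposition \ref{prop:three}, summing \eqref{term} at fixed labelling and levels gives exactly the corresponding term of $\prod_e|q_e|^{\cL/12}\,\mathcal Z(\eps)$.

\emph{Step 2: convergence.} Only wave operators $\bW_n$ with $n\leq n_\Sigma$ enter \eqref{term}. The denominators in \eqref{Wdef} have the form $E'-\lambda_e\pm j\beta\eps\xi_e$, with $E'-\lambda_e\in\delta\Z$ and $1\leq j\leq n_\Sigma$. By (a), their modulus is at least a constant times $|\eps|\,\la E'-\lambda_e\ra$. By (I2), each step of the recursion multiplies the $\Dc$-norm by at most $C\la\lambda_e\ra/|\eps|$.

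The charges at the cut $e$ are $O(\la\lambda_e\ra^{1/2})$. Lemma \ref{lem:bound} now shows that \eqref{term} is holomorphic on $0<|\eps|\leq\eps_0$. Locally uniformly there, it is bounded by
\[
\prod_e|q_e|^{\lambda_e}e^{C\la\lambda_e\ra^{1/2}}.
\]
There are at most $e^{C\la\lambda\ra^{1/2}}$ basis vectors of energy $\lambda$. So the sum of all the terms \eqref{term} converges absolutely and locally uniformly.

\emph{Step 3: cancellation of the poles.} Let $Y_{\bl}(\eps)$ be the finite sum of the terms \eqref{term} with given energies $\bl=(\lambda_e)$. Define $\Ac_\Pc^\eps$ sector by sector: it is $\sigma_\Pc\Ic_n$, taken at the twisted charges, on neutral sectors, and zero on the others. By \eqref{Sn},
\[
Y_{\bl}(\eps)=\Big(\bigotimes_\Pc\Ac_\Pc^\eps\Big)\Big(\bigotimes_e\bT_{\lambda_e}(q_e,\eps\xi_e)\Big).
\]
Only finitely many sectors contribute to this pairing. Indeed, the components of $\bT_{\lambda_e}$ have finitely many windings and electric charges bounded below, while neutrality bounds the sum of the charges at each block from above.

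By Lemmas \ref{lem:prop} and \ref{lem:bound}, each of these finitely many contributions is holomorphic at $\eps=0$. So $Y_{\bl}$ is holomorphic on the whole disk $|\eps|\leq\eps_0$. By Lemmas \ref{lem:prop} and \ref{lem:amp},
\[
Y_{\bl}(0)\prod_\Pc Z_\Pc=\Big(\bigotimes_\Pc\Ac_\Pc\Big)\Big(\bigotimes_e\bT(q_e)\bP_{\lambda_e}\Big).
\]
By Step 2, $\sum_{\bl}Y_{\bl}$ converges uniformly on the circle $|\eps|=\eps_0$. By the maximum principle, it converges uniformly on the disk. Hence $\mathcal Z$ extends holomorphically to $0$. Summing the last identity over $\bl$, and using Proposition \ref{prop:spec} and \eqref{glue}, we get $\mathcal G(\bq)=Z\,\mathcal Z(0)$ with $Z=Z'\prod_\Pc Z_\Pc$.
\end{proof}

\appendix
\section{Gaussian estimates for building blocks}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:bound}]
\emph{Step 1: the law of the boundary fields.} Let $\mathbb X=(X^j)$, indexed by the holes. On mean-zero test functions its covariance kernel is $-\log|\psi_j(w)-\psi_{j'}(w')|$. This differs from the kernel $-\mathbf 1_{j=j'}\log|w-w'|$ of the reference measure by the real part of a function holomorphic near $\D^2$. In orthonormal real coordinates the covariance is therefore $1+K$, where $K$ has exponentially decaying entries. Moreover, $K$ changes sign when all the positive Fourier modes are multiplied by $\ii$, so its spectrum is symmetric.

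The field $X$ is nondegenerate on these test functions, so $1+K>0$. As $K$ is compact, it follows that $\|K\|<1$. The density of $\mathcal N(0,1+k)$ with respect to $\mathcal N(0,1)$ lies in $L^a$ when $(a-1)k<1$. Since $K$ is of trace class, $\mathbb X$ has a density $\Theta$ that lies in $L^a$ for some $a>2$.

\emph{Step 2: the kernel.} Let $(\cdot,\cdot)$ be the complex bilinear Cameron--Martin form of $\mathbb X$. The kernel of $\Omega(\cdot\,;x)$ is
\[
k_x(\varphi)=\Kc(x)\,\Theta(\varphi)\exp\big((f_x,\varphi)-\tfrac12(f_x,f_x)\big).
\]
By H\"older's inequality it lies in $L^2$, and it is entire in $\ba$. Let $k_\emptyset$ and $f_\emptyset$ correspond to the absence of points $x_i$. Then $f_x=f_\emptyset+\ii\beta\sum_ig_{x_i}$, where $g_x=\E[X(x)\mathbb X]$ is real. Therefore
\[
\frac{|k_x|}{|k_\emptyset|}=\prod_{i,j}|x_i-z_j|^{\beta\Re\alpha_j}\prod_{i<i'}|x_i-x_{i'}|^{\beta^2}\exp\Big(\frac{\beta^2}2\sum_{i,i'}(g_{x_i},g_{x_{i'}})+\beta\sum_i(\Im f_\emptyset,g_{x_i})\Big).
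\]

\emph{Step 3: integration over $x$.} The form $(\Im f_\emptyset,\cdot)$ is integration against a smooth function, and $g_x$ is bounded in $L^2(\T)$. So $|(\Im f_\emptyset,g_x)|\leq C(1+|\ba|+|\bm|)$.

Let $G_\Pc\geq0$ be the Dirichlet Green function of $\Pc$. By the Markov property, the conditional covariance of $X$ on $\Pc$ given $\mathbb X$ is $G_\Pc+O(1)$, where the bounded term comes from the boundary averages. Hence $(g_x,g_y)=G(x,y)-G_\Pc(x,y)+O(1)$. Let $d(x)=\min(1,\operatorname{dist}(x,\partial\Pc))$. Using $G_\Pc\geq0$, and comparing $G_\Pc$ with the Green function of a disk centered at $x$, we get
\[
(g_x,g_y)\leq G(x,y)+C,\qquad(g_x,g_x)\leq-\log d(x)+C .
\]
The total power of $|x_i|_+$ in the resulting bound on $|k_x\rho^\kappa|$ is $2\beta Q-\beta^2=-4$. Thus
\[
|k_x\rho^\kappa|\leq e^{C(1+|\ba|+|\bm|)}\,|k_\emptyset|\ \prod_i\Big(d(x_i)^{-\beta^2/2}\,|x_i|_+^{-4}\prod_{\text{punctures }j}\min(1,|x_i-z_j|)^{\beta Q}\Big).
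\]
The product is integrable, because $\beta^2<2$ and $\beta Q>-2$. This proves the holomorphy of $\Ic_n$, and the bound $\|\Ic_n\|\leq e^{C(1+|\ba|+|\bm|)}\|k_\emptyset\|$.

\emph{Step 4: growth in the charges.} The norm $\|k_\emptyset\|$ is given by a Gaussian integral. So $\log\|k_\emptyset\|$ is a polynomial of degree at most two in $(\Re\ba,\Im\ba,\bm)$. Give the punctures electric charge $0$ and their given windings, and let the charges of the holes range over $\Lambda$, subject to $\sum\alpha_j=2Q$ and $\sum m_j=0$. By Lemma \ref{lem:amp} with $n=0$, the kernel $Z_\Pc\sigma_\Pc k_\emptyset$ is then a component of an amplitude. By (I1), the polynomial is bounded above at these points.

The charges in the statement lie at bounded distance from such a point, and the gradient of the polynomial grows linearly. Hence $\log\|k_\emptyset\|\leq C(1+|\ba|+|\bm|)$.
\end{proof}

\begin{thebibliography}{99}
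\small
\bibitem{BGKRV} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{The Virasoro structure and the scattering matrix for Liouville conformal field theory}, Probab. Math. Phys. 5 (2024).
\bibitem{BW} G. Baverez, B. Wu, \emph{Higher equations of motion at level 2 in Liouville CFT}, arXiv:2312.13900.
\bibitem{CU} B. Cercl\'e, R. Usciati, \emph{On the local conformal structure of Imaginary Liouville theory}, arXiv:2608.02543.
\bibitem{CRW} T. Creutzig, D. Ridout, S. Wood, \emph{Coset constructions of logarithmic $(1,p)$-models}, Lett. Math. Phys. 104 (2014); arXiv:1305.2665.
\bibitem{Cro} M. Cromer, \emph{Free field realisations of staggered modules in 2D logarithmic CFTs}, arXiv:1612.02909.
\bibitem{DF} V. Dotsenko, V. Fateev, \emph{Four-point correlation functions and the operator algebra in 2D conformal invariant theories with central charge $c\leq1$}, Nucl. Phys. B 251 (1985).
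\bibitem{Fel} G. Felder, \emph{BRST approach to minimal models}, Nucl. Phys. B 317 (1989).
\bibitem{FFHST} J. Fjelstad, J. Fuchs, S. Hwang, A. Semikhatov, I. Tipunin, \emph{Logarithmic conformal field theories via logarithmic deformations}, Nucl. Phys. B 633 (2002).
\bibitem{FBZ} E. Frenkel, D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.
\bibitem{FM} W. Fulton, R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).
\bibitem{GKR} C. Guillarmou, A. Kupiainen, R. Rhodes, \emph{Compactified imaginary Liouville theory}, Commun. Amer. Math. Soc. 5 (2025), 571--694.
\bibitem{GKRV24} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Conformal bootstrap in Liouville theory}, Acta Math. 233 (2024), 33--194.
\bibitem{GKRV21} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.
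\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem{MY} K. Mimachi, Y. Yamada, \emph{Singular vectors of the Virasoro algebra in terms of Jack symmetric polynomials}, Comm. Math. Phys. 174 (1995).
\bibitem{Nak} H. Nakano, \emph{Projective covers of the simple modules for the triplet $W$-algebra $\mathcal W_{p_+,p_-}$}, arXiv:2305.12448.
\bibitem{Ner} Yu. Neretin, \emph{On the Dotsenko--Fateev complex twin of the Selberg integral and its extensions}, Ramanujan J. (2024); arXiv:2212.09112.
\bibitem{NR} R. Nivesvivat, S. Ribault, \emph{Logarithmic CFT at generic central charge: from Liouville theory to the $Q$-state Potts model}, SciPost Phys. 10 (2021).
\bibitem{RRJ} P. Roux, S. Ribault, J. L. Jacobsen, \emph{Torus one-point functions in critical loop models}, arXiv:2604.24491.
\bibitem{SV} R. Santachiara, J. Viti, \emph{Local logarithmic correlators as limits of Coulomb gas integrals}, Nucl. Phys. B 882 (2014).
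\bibitem{TK} A. Tsuchiya, Y. Kanie, \emph{Fock space representations of the Virasoro algebra: intertwining operators}, Publ. RIMS 22 (1986).
\bibitem{TW} A. Tsuchiya, S. Wood, \emph{On the extended W-algebra of type $\mathfrak{sl}_2$ at positive rational level}, Int. Math. Res. Not. (2015); arXiv:1302.6435.
\bibitem{BCILT} Y. Xiao, Y. Xie, \emph{Boundary Compactified Imaginary Liouville Theory}, arXiv:2511.11269.
\bibitem{XX} Y. Xiao, Y. Xie, \emph{Segal's semigroup, Virasoro structure, and Ward identities in Compactified Imaginary Liouville Theory}, arXiv:2610.22170.
\end{thebibliography}
\end{document}
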